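# The structure of minimal currents in CAT(0) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the support of a mass minimizing integral current in a CAT(0) space is a Lipschitz manifold on an open and dense set. The dimension and topology of the current are arbitrary, and the ambient space need not be locally compact. This follows from a bilipschitz version of Allard's regularity theorem, valid under any upper curvature bound. The proof uses charts built from a harmonic oscillator, and a Reifenberg theorem whose errors only have to be summable point by point.

## 1 Introduction

### 1.1 Motivation and main results

Plateau's problem can be solved in every CAT(0) space and in every dimension, within the class of Ambrosio–Kirchheim integral currents [AK00a], [W05]. We ask what the solutions look like.

For the minimal discs of Lytchak and Wenger [LW17] this was answered by Stadler [St18]. Such a disc is locally embedded outside a finite set. In its intrinsic metric it is bilipschitz embedded near each point whose link is shorter than $4\pi$. The proof uses that the intrinsic metric is again CAT(0). In higher dimensions this fails, already for minimal hypersurfaces of $\mathbb R^4$. Besides, a current has no parametrization to start from.

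For currents there is Wenger's monotonicity formula [W06]. Classical partial regularity has been extended to Hilbert spaces [ADS18], [DPZ16], but it works with graphs over planes, and a CAT(0) space has no such graphs. To our knowledge, it was not known whether a minimizing current of dimension at least two in a general CAT(0) space must have a single manifold point.

**Theorem 1 (Structure).** *Let $X$ be a complete CAT($\kappa$) space and let $T$ be a mass minimizing integral $n$-current in $X$. Then an open and dense subset of $\operatorname{spt}T\setminus\operatorname{spt}\partial T$ is locally bilipschitz to $\mathbb R^n$ with respect to the metric of $X$. Near each point of this set, $T$ is an integer multiple of a bilipschitz embedded ball.*

*The set contains all points of density less than $1+\varepsilon_n$, where $\varepsilon_n>0$ depends only on $n$. In particular, it has full measure in $\operatorname{spt}T\setminus\operatorname{spt}\partial T$ if $T$ has multiplicity one.*

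Only the first variation is needed. Write $d_y=|y,\cdot|$ for the distance to $y$, and put $\rho_y=d_y^2/2$. A *varifold* in an open set $U\subset X$ is a measure $\mu=\vartheta\,\mathcal H^n\llcorner\Sigma$, finite on bounded sets, where $\Sigma\subset U$ is countably $n$-rectifiable and $\vartheta\ge1$. We denote its support in $U$ by $S$. We call $\mu$ *$\Lambda$-stationary* if

$$\int\big(nw+\langle\nabla w,\nabla\rho_y\rangle\big)\,d\mu\le\Lambda\int w\,d_y\,d\mu \tag{1}$$

for all $y\in S$ and all Lipschitz test functions $w\geq0$. In Euclidean space this holds if the mean curvature is bounded by $\Lambda$. In a CAT(0) space, minimizing currents satisfy it with $\Lambda=0$.

**Theorem 2 (Allard's theorem).** *For each $n\geq1$ there are $\varepsilon_n,C>0$ with the following property. Let $X$ be a complete CAT($\kappa$) space, let $\mu$ be a $\Lambda$-stationary varifold in $B_R(p)$, and let $p\in S$. Suppose that $0<\varepsilon\le\varepsilon_n$ and*

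$$\mu(B_R(p))\le(1+\varepsilon)\omega_nR^n,\qquad \Lambda R\le\varepsilon,\qquad \kappa R^2\le\varepsilon .$$

*Then there is a $(1+C\varepsilon)$-bilipschitz embedding $G$ of the ball $B_{2\varepsilon R}(0)\subset\mathbb R^n$ into $S$, with $G(0)=p$, whose image contains $S\cap B_{\varepsilon R}(p)$.*

The conclusion cannot be improved to $C^1$ regularity, and the linear dependence on $\varepsilon$ is optimal (Example 1). Almgren's codimension two bound for the singular set [Alm00] fails in CAT(0) spaces (Example 2).

By [St18], a proper intrinsic minimal plane whose area growth is less than twice the Euclidean one is embedded. Here is a counterpart in all dimensions.

**Theorem 3.** *Let $\mu\ne0$ be a $0$-stationary varifold defined on all of a complete CAT(0) space, and let $0<\varepsilon\le\varepsilon_n$. If $\liminf_{R\to\infty}\mu(B_R(p))/\omega_nR^n<1+\varepsilon$, then $S$ is $(1+C\varepsilon)$-bilipschitz to $\mathbb R^n$.*

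### 1.2 Overview and further results

*On Reifenberg's theorem.* In Theorem 2, the set $S$ is Gromov–Hausdorff close to $\mathbb R^n$ at all small scales. The metric Reifenberg theorem of Cheeger and Colding [CC97] turns this into bi-Hölder charts. Bilipschitz versions assume that the deviations of entire balls from flatness are summable over scales; see [GV24], and [DT12] for subsets of Euclidean space. This assumption fails at every cone point, and here cone points can be dense.

We prove a Reifenberg theorem that tolerates such points (Theorem 7). It asks for charts at consecutive scales which agree at a point $y$, up to a Euclidean isometry, with an error $\delta_k(y)$ that is summable for each fixed $y$.

*On the charts.* The error $\delta_k(y)$ will be a weighted drop of the density ratio at $y$. It is summable by monotonicity. The upper curvature bound gives a sign to the defect in the law of cosines on $S$. From this we deduce that the defect is *linear* in the density drops (Proposition 8).

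It follows that differences of squared distance functions, multiplied by a Gaussian, are approximate eigenfunctions of the harmonic oscillator on $S$. The charts are their projections to an $n$-dimensional spectral subspace. Mehler's formula shows that the changes of charts are isometries, again up to a linear error (Proposition 14).

Several ideas are borrowed. Summing density drops is the method of Naber and Valtorta [NV20]. Cheeger, Jiang and Naber [CJN21] combined differences of approximate squared distances with a spectral gap to obtain linear estimates under lower Ricci bounds. Eigenfunctions serve as charts in [JMS08]. The radial variation behind (1) appears in the proofs of the sharp filling inequality [OAI26a], [Lyt26]. Bilipschitz charts at regular points are known for geodesically complete spaces with upper curvature bounds [LN19] and for noncollapsed RCD spaces [OAI26b]. Our set $S$ need not belong to either class.

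*On the singular set.* Links of length $4\pi$ correspond to density two. Below this threshold we can bound the size of the singular set.

**Theorem 4.** *Let $\mu$ be a $\Lambda$-stationary varifold with integer multiplicity in an open subset of a complete CAT($\kappa$) space. Then its density $\Theta$ is an integer outside a set of Hausdorff dimension at most $n-1$. The open subset $\{\Theta<2\}$ of $S$ is a Lipschitz manifold away from a relatively closed set of dimension at most $n-1$.*

Three half-hyperplanes in $\mathbb R^{n+1}$ meeting at equal angles show that this bound is sharp. For higher multiplicities we do not know whether the singular set is a null set, as it is for stationary integral varifolds in Euclidean space [OAI26c].

## 2 Preliminaries from metric geometry

### 2.1 Generalities

We refer to [BH99] for CAT($\kappa$) spaces, and assume without loss of generality that $\kappa\ge0$. Balls $B_r(x)$ are open. Unless stated otherwise, $C$ denotes constants depending only on $n$, and $O(t)$ is a quantity of norm at most $Ct$. The number $\varepsilon$ is always small in terms of $n$.

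### 2.2 Rectifiable measures

Let $\mu=\vartheta\,\mathcal H^n\llcorner\Sigma$ be a varifold in $U$. We use the following facts from [Ki94] and [AK00b].

Up to a null set, $\Sigma$ is a countable disjoint union of bilipschitz images of compact subsets of $\mathbb R^n$. The metric differentials of these maps define a normed tangent space at almost every point. The density of $\mu$ equals $\vartheta$ almost everywhere, and the area formula holds.

In a CAT($\kappa$) space the tangent norms are Euclidean [Lyt04]. So a Lipschitz function $f$ has a gradient $\nabla f$ almost everywhere. It obeys the product and chain rules, vanishes almost everywhere on each level set, and is bounded by the local Lipschitz constant.

If $y$ runs through a countable dense subset of $S$, then at almost every point $|v|=\sup_y|\langle\nabla d_y,v\rangle|$ for all tangent vectors $v$ [AK00b, Theorem 3.5]. In particular, the vectors $\nabla\rho_y$ span almost every tangent space.

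The mass measure $\|T\|$ of an integral current is a varifold with integer multiplicity. For a Lipschitz map $\Phi:X\to X$, the mass $\mathbf M(\Phi_\#T)$ is at most the $\|T\|$-integral of the Jacobian of $\Phi$ [AK00a, Theorems 4.5 and 9.5]. We call $T$ *mass minimizing* if $\mathbf M(T)\le\mathbf M(T')$ for all integral currents $T'$ with $\partial T'=\partial T$.

A *test function* is a Lipschitz function whose support is bounded and has positive distance from $X\setminus U$. We write $\Delta f$ for the functional $w\mapsto-\int\langle\nabla f,\nabla w\rangle\,d\mu$ on test functions.

### 2.3 CAT($\kappa$)

From here on the curvature bound enters only through two lemmas. In both, $U=B_R(p)$ with $4\kappa R^2\le1$.

**Lemma 5.** *For every varifold in $U$ and all $x,y\in U$ we have, almost everywhere,*

$$|\nabla\rho_x-\nabla\rho_y|^2\le|x,y|^2+C\kappa(d_x+d_y)^4 .$$

*Proof.* Consider a unit speed geodesic leaving $z\in U$ in direction $v$. By the first variation formula, the derivative of $\rho_x-\rho_y$ along it is $\langle\log_zy,v\rangle-\langle\log_zx,v\rangle$. By the triangle inequality for angles, this is bounded in absolute value by $|\log_zx,\log_zy|$.

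By angle comparison, the latter distance is at most the corresponding one for the comparison triangle in the model surface. There the logarithm is $(1+C\kappa s^2)$-Lipschitz on balls of radius $s\le2R$. This gives the required bound on the local Lipschitz constant of $\rho_x-\rho_y$. ∎

For $\kappa=0$, the next computation can be found in [Lyt26, Section 5].

**Lemma 6.** *If $T$ is mass minimizing and $U\cap\operatorname{spt}\partial T=\emptyset$, then $\|T\|$ is $n\kappa R$-stationary in $U$.*

*Proof.* Fix $y\in U$ and a test function $w\ge0$. Put $r=d_y$ and $a=1-tw$, with $t>0$ small. Let $\Phi_t$ move $z\in U$ to the point of the geodesic $yz$ at distance $ar$ from $y$, and let it fix all other points. Then $\Phi_t$ is Lipschitz and $\partial(\Phi_t)_\#T=\partial T$.

Let $g$ be the scalar product on the tangent spaces. Put $\operatorname{sn}r=\sin(\sqrt\kappa\,r)/\sqrt\kappa$, read as $r$ if $\kappa=0$. Triangle comparison, in polar coordinates on the model surface, bounds the squared metric differential of $\Phi_t$ by

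$$d(ar)^2+\frac{\operatorname{sn}^2(ar)}{\operatorname{sn}^2r}\,(g-dr^2).$$

Set $h=r\operatorname{sn}'r/\operatorname{sn}r$, so that $1-\kappa r^2/2\le h\le1$. Then the Jacobian of $\Phi_t$ is at most

$$1-t\Big(\langle\nabla w,\nabla\rho_y\rangle+w|\nabla r|^2+wh\,(n-|\nabla r|^2)\Big),$$

up to a uniform error of order $t^2$. The bracket is at least $\langle\nabla w,\nabla\rho_y\rangle+nw-n\kappa R\,wr$. Since $\mathbf M((\Phi_t)_\#T)\ge\mathbf M(T)$, we obtain (1). ∎

## 3 A pointwise Reifenberg theorem

In this section $r_k=2^{-k}$.

**Theorem 7.** *Let $Y$ be a complete metric space, $p\in Y$, and let $\varepsilon>0$ be small in terms of $n$. For $k\geq0$ let $\delta_k\geq0$ be functions on $B_{2000}(p)$ such that $\sum_k\delta_k(y)\le\varepsilon$ for each $y$. Suppose that for all $x\in B_{1000}(p)$ and $k\ge0$ we are given maps $\varphi_{x,k}:B_{1000r_k}(x)\to\mathbb R^n$ with $\varphi_{x,k}(x)=0$ and the following properties.*

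*(a) $\big||\varphi_{x,k}(y)-\varphi_{x,k}(y')|^2-|y,y'|^2\big|\le\varepsilon r_k^2$ for all $y,y'$.*

*(b) Every point of $B_{1000r_k}(0)$ lies within $r_k$ of a point of the image.*

*(c) If $|x,x'|<500r_k$, then there is an isometry $A$ of $\mathbb R^n$ such that for all $y\in B_{500r_k}(x')$,*

$$|\varphi_{x',k+1}(y)-A\varphi_{x,k}(y)|\le r_k\big(\delta_k(x)+\delta_{k+1}(x')+\delta_k(y)\big).$$

*Then there is a $(1+C\varepsilon)$-bilipschitz embedding $G:B_{1/2}(0)\to Y$ with $G(0)=p$ whose image contains $B_{1/4}(p)$.*

At each scale we will construct smooth maps approximating $\varphi_{x,k}\circ G$. An ordinary partition of unity would average rotations, and so shrink lengths a little at every scale. We use a matrix valued partition of unity instead.

*Proof.* Adding $\varepsilon r_k$ to $\delta_k$ and tripling $\varepsilon$, we may assume $\inf\delta_k>0$.

**Step 1: The data.** Let $\Omega=B_1(0)\subset\mathbb R^n$. Choose maximal $r_k$-separated sets $\mathcal N_k\subset\Omega$ with $\mathcal N_0=\{0\}$, and regard them as disjoint index sets. For $b\in\mathcal N_k$ put $U_b=\Omega\cap B_{2r_k}(b)$. Let $(\psi_b)_{b\in\mathcal N_k}$ be a smooth partition of unity on $\Omega$ with $|d\psi_b|\le C/r_k$ and $\psi_b=0$ outside $B_{3r_k/2}(b)$.

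To each $b\in\mathcal N_k$ we will assign a point $y_b\in Y$ and smooth maps $\chi_b:U_b\to\mathbb R^n$ and $O_b:U_b\to \mathrm O(n)$. Given $y_b$, we choose $x_b\in B_{200r_k}(y_b)$ with

$$\delta_k(x_b)\le2\delta_k(y)\quad\text{for all }y\in B_{200r_k}(y_b). \tag{2}$$

We then set $\varphi_b=\varphi_{x_b,k}$ and

$$F_b(z,y)=O_b(z)^{-1}\big(\varphi_b(y)-\chi_b(z)\big),\qquad\theta_b=O_b^{-1}d\chi_b,\qquad V_k(z)=\bigcup_{b\in\mathcal N_k,\ z\in U_b}B_{100r_k}(y_b).$$

Let $\eta=K\varepsilon$, where $K=K(n)\ge1$ will be fixed in Step 3. Until then no constant depends on $K$, provided $\eta$ is small. We require the following for $b,c\in\mathcal N_k$.

(I) $|\theta_b-I|\le\frac12$, $\ r_k|dO_b|\le1$ and $|F_b(b,y_b)|\le3r_k$.

(II) If $z\in U_b\cap U_c$, then $|y_b,y_c|\le100r_k$, and $|F_b(z,y)-F_c(z,y)|\le\eta r_k$ for all $y\in V_k(z)$.

For $k=0$ take $y_0=p$, $O_0=I$ and $\chi_0(z)=z+\varphi_0(p)$.

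**Step 2: The next level.** Assume that the data are defined up to level $k$ and satisfy (I) and (II). For $b'\in\mathcal N_{k+1}$ choose $a\in\mathcal N_k$ with $|a-b'|<r_k$. Then $U_{b'}\subset U_a$. By (b) there is $y_{b'}$ with $|F_a(b',y_{b'})|\le r_k$. By (a) and (I), $|y_{b'},y_a|\le6r_k$.

Let $b\in\mathcal N_k$ and $z\in U_{b'}\cap U_b$. From (I) and (II) we get $|F_b(z,y_{b'})|\le3r_k$ and $|F_b(z,y_b)|\le6r_k$. Hence $|y_{b'},y_b|\le10r_k$. This gives the first half of (II) at level $k+1$. It also shows that $\overline{V_{k+1}(z)}\subset V_k(z)$ and that all points $y_b$ lie in $B_{21}(p)$.

Let $A_b$ be the isometry given by (c) for $x_b$ and $x_{b'}$. Let $\dot A_b$ be its linear part and put $Q_b=\dot A_bO_b$. Set $e_k=\delta_k+\delta_{k+1}$. By (c) and (2), for all $y\in V_{k+1}(z)$,

$$Q_b(z)F_b(z,y)=\varphi_{b'}(y)-A_b\chi_b(z)+O(r_ke_k(y)). \tag{3}$$

By (II), the isometries $v\mapsto Q_b(z)^{-1}(v-A_b\chi_b(z))$ therefore agree up to $C\eta r_k$ on $\varphi_{b'}(V_{k+1}(z))$. By (a) and (b), this set is $r_{k+1}$-dense in a ball of radius $90r_{k+1}$. Hence $|Q_b-Q_a|\le C\eta$.

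Define $Z_b$ by the Cayley transform $I+Z_b=2Q_a(Q_a+Q_b)^{-1}$. Then $Z_b$ is antisymmetric, $|Z_b|\le C\eta$, and $(I+Z_b)Q_b=(I-Z_b)Q_a$. On $U_{b'}$ put

$$Z=\sum_b\psi_bZ_b,\qquad P_b=\psi_b(I+Z)^{-1}(I+Z_b).$$

Thus $\sum_bP_b=I$ and $|dP_b|\le C/r_k$. Define

$$\chi_{b'}=\sum_bP_b\,(A_b\chi_b),\qquad O_{b'}=\sum_bP_bQ_b=(I+Z)^{-1}(I-Z)Q_a .$$

The matrix $O_{b'}$ is orthogonal because $Z$ is antisymmetric.

The matrices $W_b=O_{b'}^{-1}P_bQ_b$ satisfy $\sum_bW_b=I$ and $|W_b-\psi_bI|\le C\eta$. From (3) and $\sum_bdP_b=0$ we obtain

$$F_{b'}=\sum_bW_bF_b+O(r_ke_k(y)),\qquad \theta_{b'}=\sum_bW_b\theta_b+O_{b'}^{-1}\sum_b(dP_b)(A_b\chi_b-A_a\chi_a). \tag{4}$$

**Step 3: The estimates.** The matrix $O_{b'}$ is a smooth function of the $\psi_b$ and $Q_b$. Where all $Q_b$ coincide, its differential is $\sum\psi_b\,dQ_b$. Hence

$$r_{k+1}|dO_{b'}|\le\tfrac12\max_br_k|dO_b|+C\eta,$$

and by iteration $r_{k+1}|dO_{b'}|\le C\eta$.

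Fix $z\in\Omega$ and $y\in V_{k+1}(z)$, and write $e_j=e_j(y)$. For $j\le k+1$, take maxima over all $b,c\in\mathcal N_j$ with $z\in U_b\cap U_c$, and put

$$f_j=\max\frac{|F_b(z,y)|}{r_j},\qquad o_j=\max\frac{|F_b(z,y)-F_c(z,y)|}{r_j},\qquad t_j=\max|\theta_b(z)-\theta_c(z)|.$$

Note that $o_0=t_0=0$. Let $j\le k$ and $b'\in\mathcal N_{j+1}$ with $z\in U_{b'}$. Since $\sum_b(W_b-\psi_bI)=0$, formula (4) gives

$$\Big|F_{b'}-\sum_b\psi_bF_b\Big|\le Cr_j(\eta o_j+e_j).$$

The sum on the left does not depend on $b'$. Consequently

$$o_{j+1}\le\tfrac12o_j+Ce_j,\qquad f_j\le\tfrac12f_{j+1}+C(o_j+e_j). \tag{5}$$

The first inequality yields $\sum_{j\le k+1}o_j\le C_1\varepsilon$, with $C_1\geq1$ independent of $K$. We fix $K=C_1$. Then (II) holds at level $k+1$. For $b'\in\mathcal N_{k+1}$ we also get $|F_{b'}(b',y_{b'})|\le r_k+C\eta r_k\le3r_{k+1}$.

Since $y\in V_k(z)$, we have $f_k\le C$. So the second inequality in (5) yields $\sum_{j\le k}f_j\le C$. By (3), at level $j$,

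$$|A_b\chi_b-A_a\chi_a|\le Cr_ju_j,\qquad\text{where }u_j=o_j+\eta f_j+e_j\text{ and }\sum_{j\le k}u_j\le C\varepsilon .$$

Now (4) gives $|\theta_{b'}-\sum_b\psi_b\theta_b|\le C(\eta t_j+u_j)$. Hence $t_{j+1}\le\frac12t_j+Cu_j$, and $\sum t_j\le C\varepsilon$. Summing the errors over $j$, we find $|\theta_{b'}-I|\le C\varepsilon$ at level $k+1$.

This completes the induction. At every level we have shown

$$|\theta_b-I|+r_k|dO_b|\le C\varepsilon. \tag{6}$$

**Step 4: The embedding.** By completeness, $\bigcap_kV_k(z)$ is a single point $G(z)$. For $y=G(z)$ the $f_j$ are bounded and (5) holds for all $j$. Hence $f_j\le C\varepsilon$, that is,

$$|\varphi_b\circ G-\chi_b|\le C\varepsilon r_k\quad\text{on }U_b,\quad b\in\mathcal N_k. \tag{7}$$

Any two distinct points $z,z'\in\Omega$ lie in a common $U_b$, $b\in\mathcal N_k$, with $|z-z'|\ge r_k/2$. By (6) and the convexity of $U_b$,

$$\chi_b(z')-\chi_b(z)=O_b(z)(z'-z)+O(\varepsilon|z'-z|).$$

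Together with (7) and (a), this shows that $G$ is $(1+C\varepsilon)$-bilipschitz.

Let $y\in B_{1/2}(p)$. By (7) and (a), the point $G(\varphi_0(y)-\varphi_0(p))$ is $C\sqrt\varepsilon$-close to $y$. So $|y,G(\cdot)|$ attains its minimum $s\le C\sqrt\varepsilon$ at some $z\in B_{3/4}(0)$.

Suppose $s>0$. Choose $k$ with $r_k/4<s\le r_k/2$ and $b\in\mathcal N_k$ with $|z-b|<r_k$. Then $z'=z+F_b(z,y)$ lies in $U_b$, and $|\chi_b(z')-\varphi_b(y)|\le C\varepsilon r_k$. Hence $|G(z'),y|\le C\sqrt\varepsilon\,r_k<s$, a contradiction.

Thus the image of $G$ contains $B_{1/2}(p)$, and $|G^{-1}(p)|\le C\sqrt\varepsilon$. Restrict $G$ to the ball of radius $1/2$ around $G^{-1}(p)$ and translate. ∎

## 4 Stationary varifolds

Throughout this section, $\mu$ is a $\Lambda$-stationary varifold in $U=B_R(p)$, and

$$\Lambda R\le\varepsilon,\qquad\kappa R^2\le\varepsilon,\qquad\mu(U)\le M\omega_nR^n\quad\text{for some }M\geq1 .$$

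In Subsections 4.1 and 4.2, constants may also depend on an upper bound for $M$. Afterwards $M=1+\varepsilon$.

### 4.1 Monotonicity

For $y\in S$ put

$$\sigma_y=\Delta\rho_y-n\mu,\qquad\nu_y^2=d_y^2-|\nabla\rho_y|^2\geq 0,\qquad\Theta(y,s)=\frac{\mu(B_s(y))}{\omega_ns^n}.$$

Condition (1) says that $\sigma_y\ge-\Lambda d_y\mu$.

Let $0<t<s<R-|p,y|$ be radii whose spheres around $y$ are $\mu$-null. The inequalities below extend to other radii by approximation. Let $k=(\max\{d_y,t\}^{-n}-s^{-n})_+$ and let $f$ be Lipschitz. Writing out $\sigma_y(fk)$ gives, with balls centered at $y$,

$$\frac n{s^n}\int_{B_s}f\,d\mu-\frac n{t^n}\int_{B_t}f\,d\mu=\int k\langle\nabla f,\nabla\rho_y\rangle\, d\mu+\sigma_y(fk)+n\int_{B_s\setminus B_t}\frac{f\nu_y^2}{d_y^{n+2}}\,d\mu. \tag{8}$$

Take $f=1$. Summing over dyadic annuli gives $\int kd_y\,d\mu\le C(n)\,s\sup_{[t,s]}\Theta(y,\cdot)$. Absorbing the supremum, we get

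$$\Theta(y,t)\le(1+C(n)\Lambda s)\,\Theta(y,s).$$

So the density $\Theta(y)=\lim_{t\to0}\Theta(y,t)$ exists and is upper semicontinuous. It is at least $1$ almost everywhere, hence everywhere on $S$. Therefore

$$1-C(n)\varepsilon\le\Theta(y,s)\le(1+C(n)\varepsilon)\,M\Big(1-\frac{|p,y|}R\Big)^{-n}\qquad\text{for }s<R-|p,y|. \tag{9}$$

In particular, $S\cap\bar B_s(p)$ is compact for $s<R$, and $\sigma_y$ is a signed Radon measure on $S$.

Write $\operatorname{av}_sf(y)=(\omega_ns^n)^{-1}\int_{B_s(y)}f\,d\mu$. For $f\ge0$ and $t\to0$, formula (8) gives the mean value inequality

$$f(y)\le\operatorname{av}_sf(y)+C\int_{B_s(y)}(|\nabla f|+\Lambda f)\,d_y^{1-n}\,d\mu. \tag{10}$$

For $y\in S\cap B_{R/10}(p)$ consider the measure

$$m_y=d_y^{-n}\big(|\sigma_y|+d_y^{-2}\nu_y^2\,\mu\big)\llcorner B_{R/2}(y).$$

Use (8) with $f=1$, $t\to0$ and $s\to R-|p,y|$, together with $|\sigma_y|\le\sigma_y+2\Lambda d_y\mu$. This shows that $\sigma_y$ has no atom at $y$, and that $m_y$ has total mass at most $C(M-1+\varepsilon+|p,y|/R)$.

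**Definition.** The *defect* of $y$ at scale $r$ is

$$\delta(y,r)=\frac rR+\int\min\Big\{\frac{d_y}r,\frac r{d_y}\Big\}\,dm_y .$$

It tends to zero with $r$. Summing under the integral gives

$$\sum_{k\ge0}\delta(y,2^{-k}r)\le C\Big(M-1+\varepsilon+\frac{|p,y|+r}R\Big). \tag{11}$$

Directly from the definition, for $s\le R/2$,

$$\delta(y,s)\le\max\Big\{\frac sr,\frac rs\Big\}\delta(y,r),\qquad|\sigma_y|(B_s(y))+\frac1{s^2}\int_{B_s(y)}\nu_y^2\,d\mu\le s^n\delta(y,s). \tag{12}$$

### 4.2 The law of cosines

Put

$$\Gamma_{xy}=\langle\nabla\rho_x,\nabla\rho_y\rangle-\big(\rho_x+\rho_y-\tfrac12|x,y|^2\big).$$

This function vanishes if $S$ is a Euclidean space. In general $\Gamma_{xx}=-\nu_x^2$, and

$$2\Gamma_{xy}=|x,y|^2-|\nabla\rho_x-\nabla\rho_y|^2-\nu_x^2-\nu_y^2. \tag{13}$$

**Proposition 8 (Key estimate).** *For $x,y\in S\cap B_{R/10}(p)$ and $|x,y|<s\le R/4$,*

$$\int_{B_s(x)}|\Gamma_{xy}|\,d\mu\le Cs^{n+2}\big(\delta(x,s)+\delta(y,s)\big).$$

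*Proof.* Note that $\Lambda s$ and $\kappa s^2$ are at most $s/R\le\delta(x,s)$. By (13), Lemma 5 and (12), the negative part of $\Gamma_{xy}$ satisfies the estimate. It remains to bound $\int_{B_s(x)}\Gamma_{xy}\,d\mu$ from above.

Let $\ell=\rho_x+\rho_x(y)-\rho_y$. Then $|\ell|\le Csd_x$ on $B_s(x)$, and

$$\Delta\ell=\sigma_x-\sigma_y,\qquad\Gamma_{xy}=\ell-\langle\nabla\ell,\nabla\rho_x\rangle-\nu_x^2 .$$

Testing $\Delta\ell$ with $(s^2/2-\rho_x)_+$ and using (12), we get

$$\Big|\int_{B_s(x)}\langle\nabla\ell,\nabla\rho_x\rangle\,d\mu\Big|\le Cs^{n+2}\big(\delta(x,s)+\delta(y,s)\big).$$

To bound $\int_{B_s(x)}\ell\,d\mu$ from above, apply (8) with center $x$ and $f=\ell$. The last two terms are at most

$$Cs\int_{B_s(x)}d_x\,dm_x\le Cs^2\delta(x,s).$$

Regard $k$ as a function of the radius and put $h=\int_{d_x}^\infty\tau k(\tau)\,d\tau$. This test function vanishes outside $B_s(x)$ and satisfies $\nabla h=-k\nabla\rho_x$ and $0\le h\le sd_x^{1-n}$. So the first term on the right of (8) equals

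$$\sigma_x(h)-\sigma_y(h)\le s\int_{B_s(x)}d_x\,dm_x+\Lambda\int hd_y\,d\mu\le Cs^2\delta(x,s).$$

Only the lower bound for $\sigma_y$ was used here. Letting $t\to0$, we obtain $\int_{B_s(x)}\ell\,d\mu\le Cs^{n+2}\delta(x,s)$. ∎

### 4.3 The harmonic oscillator

From now on $M=1+\varepsilon$. Fix a center $x\in S$ with $|p,x|\le10^4\varepsilon R$ and a scale $r\le4\varepsilon R$. Rescale so that $r=1$. Then $R\ge1/(4\varepsilon)$.

Write $\rho=\rho_x$ and $\delta(y)=\delta(y,1)$. For $y\in S\cap B_{2000}(x)$ we have $1/R\le\delta(y)\le C\varepsilon$. Norms and scalar products of functions refer to $\mu$ on $D=S\cap B_{R/4}(p)$.

On Lipschitz functions with compact support in $D$, consider the form

$$q(f)=\int\big(|\nabla f|^2+2\rho f^2\big)\,d\mu .$$

This form is closable. Indeed, let $f_i\to0$ and $\nabla f_i\to\xi$ in $L^2$. Truncating $f_i$ at $\pm\|f_i\|_2^{1/2}$ changes it only on sets whose measure tends to zero. So we may assume that $f_i\to0$ uniformly. Since $\Delta\rho_y$ is a measure, integration by parts gives $\int w\langle\xi,\nabla\rho_y\rangle\, d\mu=0$ for all $y\in S$ and all test functions $w$. Hence $\xi=0$.

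The closure of $q$ is a Dirichlet form on $L^2(D)$. Let $H=-\Delta+2\rho$ be the associated self-adjoint operator, and put

$$N=\tfrac12(H-n).$$

On $\mathbb R^n$ this operator has spectrum $\{0,1,2,\dots\}$. Let $E$ be the spectral subspace of $N$ for the interval $[\frac12,\frac32]$, and let $\Pi$ be the orthogonal projection onto $E$.

**Lemma 9.** *The spectrum of $N$ is discrete. For $f\in E$ we have $\|f\|_\infty\le C\|f\|_2$. For every $f$ in the domain of $N$,*

$$\|f\|_\infty\le C\big(\|f\|_2+\|(N-1)f\|_\infty\big).$$

*Proof.* Apply (10) to $|f|$, and use (9) and Schur's test. For $s\le1$ this gives

$$\|f\|_2\le Cs^{-n/2}\|f\|_1+Cs\big(\|\nabla f\|_2+\|f\|_2\big).$$

For $s\ge1$ the inequality is trivial. Optimizing over $s$ gives Nash's inequality

$$\|f\|_2^{2+4/n}\le C\big(q(f)+\|f\|_2^2\big)\|f\|_1^{4/n}.$$

For a Dirichlet form, this implies $\|e^{-t(H+1)}\|_{2\to\infty}\le Ct^{-n/4}$ [Dav89, Theorem 2.4.6]. Thus $\|e^{-N}\|_{2\to\infty}\le C$. Since $\mu(D)$ is finite, $e^{-N}$ is Hilbert–Schmidt. This gives the first two claims.

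The third follows from $\|e^{-tH}\|_{\infty\to\infty}\le1$ and the identity

$$f=e^{1-N}f+\int_0^1e^{t(1-N)}(N-1)f\,dt .\qquad∎$$

Let $y_0=x$ and $y_1,\dots,y_m\in S\cap B_{2000}(x)$. A *Gaussian function* is an expression

$$g=P(\rho_{y_0},\dots,\rho_{y_m})\exp\Big(-\sum a_i\rho_{y_i}\Big),\qquad P\text{ a polynomial},\quad a_i\in\mathbb R,\quad\sum a_i\ge1 .$$

Let $N^\flat g$ be the Gaussian function obtained by evaluating $\frac12(-\Delta+2\rho-n)g$ with the chain rule and the *Euclidean rules*

$$\Delta\rho_{y_i}=n,\qquad\langle\nabla\rho_{y_i},\nabla\rho_{y_j}\rangle=\rho_{y_i}+\rho_{y_j}-\tfrac12|y_i,y_j|^2 .$$

In the next two lemmas $\bar\delta=\sum_i\delta(y_i)$. There the constants also depend on $m$, on the degree of $P$, and on bounds for its coefficients and for the $a_i$.

**Lemma 10.** *For every bounded $f$ in the domain of $N$,*

$$|\langle g,Nf\rangle-\langle N^\flat g,f\rangle|\le C\bar\delta\,\big(\|f\|_\infty+\|Nf\|_2\big).$$

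*Proof.* Let $\zeta$ be a fixed smooth function of $\rho/R^2$ which equals $1$ on $B_{R/10}(x)$ and vanishes outside $B_{R/5}(x)$. Write $\zeta g=F(\rho_{y_0},\dots,\rho_{y_m})$. Since $|\rho_{y_i}-\rho|\le C(1+d_x)$, the partial derivatives $F_i$ and $F_{ij}$ are bounded on $S$ by $Ce^{-\rho/2}$.

The measure $\Delta(\zeta g)$ differs from its value under the Euclidean rules by

$$\sum_iF_i\,\sigma_{y_i}+\sum_{i,j}F_{ij}\,\Gamma_{y_iy_j}\,\mu .$$

Sum over dyadic annuli, using (12) and Proposition 8. This shows that the difference has total variation at most $C\bar\delta$. The terms involving $1-\zeta$ or derivatives of $\zeta$ have $L^1$ and $L^2$ norms at most $C/R\le C\bar\delta$.

Hence, for Lipschitz $f$ with compact support in $D$,

$$\Big|\tfrac12\big(q(\zeta g,f)-n\langle\zeta g,f\rangle\big)-\langle N^\flat g,f\rangle\Big|\le C\bar\delta\|f\|_\infty .$$

By truncation, every bounded $f$ in the form domain is a weak limit there of such functions bounded by $\|f\|_\infty$. So the inequality extends to $f$. Finally, $|\langle(1-\zeta)g,Nf\rangle|\le C\bar\delta\|Nf\|_2$. ∎

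**Lemma 11.** *Suppose that $N^\flat g=jg$ for an integer $j$.*

*(i) If $j\ne1$, then $\|\Pi g\|_2\le C\bar\delta$.*

*(ii) If $j=1$, then $|\langle g-\Pi g,\xi\rangle|\le C\bar\delta\,(\|\xi\|_2+\|\xi\|_\infty)$ for all bounded $\xi$.*

*Proof.* For (i), apply Lemma 10 to $f=(N|_E-j)^{-1}\xi$, where $\xi\in E$ is a unit vector. For (ii), apply it to $f=(N|_{E^\perp}-1)^{-1}(\xi-\Pi\xi)$. Both inverses have norm at most $2$, and Lemma 9 bounds $\|f\|_\infty$. ∎

### 4.4 Charts

For $y,y'\in S$ put

$$\ell_y=\rho+\rho(y)-\rho_y,\qquad(y|y')=\ell_y(y').$$

If $S=\mathbb R^n$ and $x=0$, then $\ell_y=\langle y,\cdot\rangle$. The Euclidean rules become

$$\Delta\rho=n,\quad\Delta\ell_y=0,\quad|\nabla\rho|^2=2\rho,\quad\langle\nabla\rho,\nabla\ell_y\rangle=\ell_y,\quad\langle\nabla\ell_y,\nabla\ell_{y'}\rangle=(y|y').$$

Under these rules,

$$N^\flat(Pe^{-\rho})=\big(\langle\nabla\rho,\nabla P\rangle-\tfrac12\Delta P\big)e^{-\rho}.$$

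So $e^{-\rho}$ and $\ell_ye^{-\rho}$ are eigenfunctions of $N^\flat$, with eigenvalues $0$ and $1$.

**Definition.** The *chart* with center $x$ and scale $1$ is the map

$$\varphi:S\cap B_{1000}(x)\to E,\qquad\varphi(y)=c\,\Pi(\ell_ye^{-\rho}),\qquad c=\sqrt2\,\pi^{-n/4}.$$

It satisfies $\varphi(x)=0$. Charts at other scales are defined by rescaling.

**Lemma 12.** *For all $y,y'$ we have $\|\varphi(y)-\varphi(y')\|_2^2=|y,y'|^2+O(\varepsilon)$.*

*Proof.* Test $\Delta\ell_y=\sigma_x-\sigma_y$ with $\zeta\ell_{y'}e^{-2\rho}$, and estimate the errors as in Lemma 10. This gives

$$\int_D\big((y|y')-2\ell_y\ell_{y'}\big)e^{-2\rho}\,d\mu=O(\varepsilon).$$

By (9), $\int_De^{-2\rho}d\mu=\pi^{n/2}+O(\varepsilon)$. Lemma 11(ii) now yields $\langle\varphi(y),\varphi(y')\rangle=(y|y')+O(\varepsilon)$, and the claim follows. ∎

**Lemma 13.** *If $\varepsilon$ is small, then $\dim E=n$, and every point of the ball $B_{1000}(0)\subset E$ lies within distance $1$ of a point of the image of $\varphi$.*

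*Proof.* Consider a sequence of counterexamples with $\varepsilon\to0$. We suppress the index and pass to subsequences freely.

*The limit is Euclidean.* By (9), the spaces $(S,\mu,x)$ converge in the pointed measured Gromov–Hausdorff sense to a complete space $(Y,\mu_\infty,x_\infty)$. In $Y$, every ball of radius $s$ has measure $\omega_ns^n$.

Take finitely many points $y_i\in S$ at bounded distance from $x$. By (11) and Proposition 8, there are points $z\in S$ at which all $\Gamma_{y_iy_j}$ tend to zero. By (13), the vectors $\nabla\rho_{y_i}(z)\in\mathbb R^n$ have mutual distances $|y_i,y_j|+o(1)$.

So every finite subset of $Y$ embeds isometrically in $\mathbb R^n$. We may therefore regard $Y$ as a closed subset of $\mathbb R^n$, with $x_\infty=0$. By differentiation of measures, $\mu_\infty=\mathcal L^n\llcorner Y$. Then $Y$ has full measure in every ball around $0$, so $Y=\mathbb R^n$.

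Choose $y_1,\dots,y_n\in S$ converging to the standard basis. The vectors $\varphi(y_i)$ are asymptotically orthonormal, so $\dim E\ge n$. If equality holds, then by Lemma 12 the maps $\varphi$ converge to a linear isometry, and the second claim holds eventually.

Hence we may assume that there are unit vectors $f\in E$ orthogonal to all $\varphi(y_i)$. They satisfy $\|f\|_\infty\le C$ and $q(f)\le n+3$.

*The functions $f$ tend to zero weakly.* Orthonormalize the $\ell_{y_i}$ with respect to the Gram matrix $(y_i|y_j)$. We get functions $u=(u_1,\dots,u_n)$ converging to the coordinates of $\mathbb R^n$. For each Hermite polynomial $h_\alpha$, the function $h_\alpha(u)e^{-\rho}$ is an eigenfunction of $N^\flat$ with eigenvalue $|\alpha|$.

Its scalar product with $f$ vanishes if $|\alpha|=1$. Otherwise it tends to zero, by Lemma 11(i). Any weak limit of $f\mu$ has a density in $L^2(\mathbb R^n)$, and the Hermite functions are complete. So $f\mu\to0$ weakly.

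*The functions $f$ tend to zero strongly.* Fix $\varrho>0$ and $0<s\le1$. Let $h\ge0$ be Lipschitz and supported in $B_{2\varrho}(x)$. By (9) and (10),

$$\|\operatorname{av}_sh-h\|_1=\int(\operatorname{av}_sh-h)\,d\mu+2\int(h-\operatorname{av}_sh)_+\,d\mu\le o(1)\|h\|_1+Cs\big(\|\nabla h\|_1+\|h\|_1\big).$$

Taking positive and negative parts and approximating, we may apply this bound to $h=wf$. Here $w$ is a fixed cutoff function of $d_x$ which equals $1$ on $B_\varrho(x)$.

By weak convergence and boundedness, $\operatorname{av}_s(wf)\to0$ uniformly. So $\limsup\|wf\|_1\le C(\varrho)s$ for every $s$, and therefore $\|wf\|_1\to0$. Thus

$$1=\|f\|_2^2\le C\|wf\|_1+\frac{q(f)}{\varrho^2}\le o(1)+\frac{n+3}{\varrho^2}.$$

This is a contradiction for large $\varrho$. ∎

### 4.5 Changing charts

Let $x'\in S\cap B_{500}(x)$ be another admissible center. We mark with a prime the objects belonging to $x'$ and the scale $1/2$. In our present units, put $\rho'=\rho_{x'}$ and $\ell'_y=\rho'+\rho'(y)-\rho_y$. Then $E'$ is a subspace of the same space $L^2(D)$, and

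$$\varphi'(y)=2^{n/2+1}c\,\Pi'(\ell'_ye^{-4\rho'}).$$

**Proposition 14.** *There is an affine isometry $A:E\to E'$ such that for all $y\in S\cap B_{500}(x')$,*

$$\|\varphi'(y)-A\varphi(y)\|_2\le C\big(\delta(x)+\delta(x')+\delta(y)\big).$$

*Proof.* The function $W=e^{\rho-4\rho'}$ is bounded by $C$. Define

$$L:E\to E',\qquad Lf=2^{n/2+1}\,\Pi'(Wf).$$

This operator has norm at most $C$ and does not depend on $y$.

Fix $y$, and put $\bar\delta=\delta(x)+\delta(x')+\delta(y)$. Let $\ell=\ell_y-\ell_{x'}$ and $\beta=\ell(x')$, so that $\ell'_y=\ell-\beta$. Set

$$g=\ell e^{-\rho},\qquad g'=\ell'_ye^{-4\rho'},\qquad v=\varphi(y)-\varphi(x')=c\,\Pi g,\qquad v'=\varphi'(y).$$

We claim that

$$Lv=v'+O(\bar\delta),\qquad L^*v'=v+O(\bar\delta). \tag{14}$$

This suffices. By Lemma 13 there is a polar decomposition $L=A_0|L|$ with a linear isometry $A_0:E\to E'$. By (14),

$$(|L|-1)v=(|L|+1)^{-1}(L^*L-1)v=O(\bar\delta).$$

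Hence $v'=A_0v+O(\bar\delta)$, and we can take $A=A_0(\,\cdot-\varphi(x'))$.

To prove (14), apply Lemma 11(ii) to $g$ and $\xi=Wf'$, for unit vectors $f'\in E'$. These are bounded by Lemma 9. We get $\Pi'W\Pi g=\Pi'Wg+O(\bar\delta)$. Now $Wg=g'+\beta e^{-4\rho'}$, and $\Pi'e^{-4\rho'}=O(\bar\delta)$ by Lemma 11(i). This proves the first equation.

In the same way, Lemma 11(ii) at the center $x'$ gives

$$L^*v'=c\,\Pi(2^{n+2}Wg')+O(\bar\delta).$$

We join $g$ to $2^{n+2}Wg'$ by the family that Mehler's formula suggests. For $\tau\in[0,1]$ put

$$s=1-\tfrac34\tau^2,\qquad u=\rho-\tau\ell_{x'}+\tau^2\rho(x'),\qquad\lambda=\ell-\tau\beta,$$

$$P=s^{-n/2-1}\lambda\, e^{-2u/s},\qquad K_\tau=e^\rho P .$$

Then $K_0=g$. At $\tau=1$ we have $u=\rho'$, so $K_1=2^{n+2}Wg'$. The functions $K_\tau$, $\dot K_\tau=\partial_\tau K_\tau$ and $\ddot K_\tau$ are Gaussian, with uniformly bounded coefficients.

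We compute with the Euclidean rules. Let $\mathcal D=\langle\nabla\rho,\nabla\,\cdot\,\rangle+\tau\partial_\tau$. Then

$$\Delta u=n,\qquad|\nabla u|^2=2u,\qquad\Delta\lambda=0,\qquad\langle\nabla u,\nabla\lambda\rangle=\lambda,$$

$$\mathcal Du=2u,\qquad\mathcal D\lambda=\lambda,\qquad\mathcal Ds=2(s-1).$$

It follows that

$$\Delta P=\Big(\frac{8u}{s^2}-\frac{2n+4}s\Big)P,\qquad\mathcal DP=\Big(\frac{n+2}s-\frac{4u}{s^2}-n-1\Big)P .$$

Since $N^\flat(e^\rho P)=e^\rho\big(-\frac12\Delta P-\langle\nabla\rho,\nabla P\rangle-nP\big)$, we find $N^\flat K_\tau=K_\tau+\tau\dot K_\tau$. Differentiating in $\tau$ gives

$$N^\flat\dot K_\tau=2\dot K_\tau+\tau\ddot K_\tau .$$

Let $f\in E$ be a unit eigenfunction with eigenvalue $\alpha\le3/2$, and put $h(\tau)=\langle\dot K_\tau,f\rangle$. Lemma 10 gives $\tau\dot h+(2-\alpha)h=O(\bar\delta)$, that is,

$$\frac d{d\tau}\big(\tau^{2-\alpha}h\big)=O(\tau^{1-\alpha}\bar\delta).$$

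The function $h$ is bounded and $2-\alpha\ge1/2$. So integration from $0$ gives $h=O(\bar\delta)$. Therefore $\Pi K_1=\Pi K_0+O(\bar\delta)$, which is the second equation in (14). ∎

## 5 The structure theorems

*Proof of Theorem 2.* Rescale so that $4\varepsilon R=1$, and let $Y=S\cap\bar B_{R/2}(p)$. Let $\varphi_{x,k}$ be the chart with center $x$ and scale $2^{-k}$, with its target identified isometrically with $\mathbb R^n$. Put $\delta_k=C\delta(\cdot,2^{-k})$.

By (11), $\sum_k\delta_k\le C\varepsilon$ on $Y\cap B_{2000}(p)$. Lemma 12, Lemma 13 and Proposition 14 give conditions (a), (b) and (c), with $C\varepsilon$ in place of $\varepsilon$. So Theorem 7 applies. ∎

*Proof of Theorem 1.* Let $\mathcal R$ be the set of points of $S=\operatorname{spt}T\setminus\operatorname{spt}\partial T$ which have a neighborhood in $S$ bilipschitz to an open subset of $\mathbb R^n$. This set is open. By Lemma 6 and Theorem 2, applied to small balls, it contains every point of density less than $1+\varepsilon_n$.

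Let $V\subset S$ be open and nonempty, and let $a=\inf_V\Theta\ge1$. Choose $p\in V$ with $\Theta(p)<(1+\varepsilon_n)a$. In a small ball around $p$, the measure $\|T\|/a$ still has multiplicity at least $1$. It satisfies the assumptions of Theorem 2, so $p\in\mathcal R$. Thus $\mathcal R$ is dense.

Finally, let $G$ be a bilipschitz parametrization near $p\in\mathcal R$. For almost every small $s$, the current $T_s=T\llcorner B_s(p)$ is integral and has no boundary in $B_s(p)$. By the constancy theorem, $(G^{-1})_\#T_s$ is an integer multiple of $[\![\mathbb R^n]\!]$ near $G^{-1}(p)$. Pushing forward by $G$ gives the claimed form of $T$. ∎

*Proof of Theorem 3.* We may take $p\in S$. Theorem 2 applies along a sequence $R\to\infty$, and $S$ is proper by (9). By Arzelà–Ascoli, the maps $G$ subconverge to a $(1+C\varepsilon)$-bilipschitz embedding $\mathbb R^n\to S$. Each point of $S$ eventually has a preimage under $G$, and these preimages stay bounded. So the limit is onto. ∎

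For Theorem 4 we use Allard's strong constancy lemma [All86, Section 1] in the following form. Let $h_i\geq0$ be bounded in $L^1(B_1)$, where $B_1\subset\mathbb R^n$. Suppose that $\nabla h_i=\operatorname{div}X_i+Y_i$, with matrix valued measures $X_i$ and vector valued measures $Y_i$ tending to zero in total variation. Then there are constants $c_i$ with $h_i-c_i\to0$ in $L^1(B_{1/2})$.

*Proof of Theorem 4.* The second claim follows from the first and Theorem 2. The first is local, so we work in $S\cap B_{R/10}(p)$ in the setting of Subsection 4.1.

Fix $\tau,\beta\in(0,1)$. Let $Z(\eta,s)$ be the set of points $y$ with $\operatorname{dist}(\Theta(y),\mathbb Z)\ge\tau$ and

$$\delta(y,r)+|\Theta(y,r)-\Theta(y)|<\eta\quad\text{for all }r\le s .$$

For fixed $\eta>0$, these sets exhaust $\{\operatorname{dist}(\Theta,\mathbb Z)\ge\tau\}$ as $s\to0$.

We claim that for small $\eta$ the following holds. If $x\in Z(\eta,s)$ and $r\le s$, then every $\beta r$-separated subset of $Z(\eta,s)\cap B_r(x)$ has at most $(3/\beta)^{n-1}$ points. Iterating the resulting covers gives

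$$\dim Z(\eta,s)\le(n-1)\frac{\log(3/\beta)}{\log(1/\beta)}.$$

Letting $s$, $\beta$ and $\tau$ tend to zero, in this order, then proves the theorem.

Suppose the claim fails along a sequence $\eta\to0$, and rescale so that $r=1$. Keep a fixed number, larger than $(3/\beta)^{n-1}$, of the separated points. As in Lemma 13, they subconverge together with $x$ to a configuration in the closed unit ball of $\mathbb R^n$, with $x$ at the origin. By a volume count, this configuration does not lie in a hyperplane.

So $n$ of the points have a uniformly positive definite Gram matrix $(y_i|y_j)$. Orthonormalizing the $\ell_{y_i}$ gives maps $u=(u_1,\dots,u_n)$ which are uniformly Lipschitz on $B_2(x)$. By (12) and Proposition 8, on $B_2(x)$ the measures $\Delta u_i$ tend to zero in total variation, and the functions

$$\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij},\qquad\langle\nabla\rho_x,\nabla u_i\rangle-u_i,\qquad\nu_x^2$$

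tend to zero in $L^1$.

Since the tangent spaces have dimension $n$, the Jacobian $J$ of $u$ tends to $1$ in $L^1$, and $|u|-d_x\to0$ in measure. By (9) and the Lipschitz bound, the last convergence is uniform on $S\cap B_{3/2}(x)$.

By the area formula, $u_\#(J\mu\llcorner B_{3/2}(x))=h\mathcal L^n$ with an integer valued function $h$. For $w\in C_c^\infty(B_1)$ we have, integrating over $B_{3/2}(x)$ on the right,

$$\int h\,\partial_iw\,d\mathcal L^n=\sum_j\int(\partial_jw\circ u)\big(J\delta_{ij}-\langle\nabla u_i,\nabla u_j\rangle\big)\,d\mu-\int w\circ u\;d(\Delta u_i).$$

By the strong constancy lemma, $h$ is asymptotically constant in $L^1(B_{1/2})$. Its mean value there is $\Theta(x)+o(1)$. Since $h$ is integer valued, this contradicts $\operatorname{dist}(\Theta(x),\mathbb Z)\ge\tau$. ∎

**Example 1.** Let $X$ be the product of $\mathbb R^{n-2}$ with a Euclidean cone of angle $2\pi(1+\varepsilon)$. It carries no nonzero integral $n$-cycle, so every oriented ball in $X$ is mass minimizing. Balls centered on the axis have measure $(1+\varepsilon)\omega_nr^n$. An $L$-bilipschitz chart at a point of the axis therefore satisfies $L^{2n}\ge1+\varepsilon$. So the constant in Theorem 2 has the right order.

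Replace the cone by a CAT(0) plane with a dense set of cone points. We obtain minimizing currents of which no open piece is a Riemannian manifold, even one with a merely continuous metric.

**Example 2.** Glue two copies of $\mathbb R^n$ along a closed half-space, as in the last example of [St18]. The result is CAT(0). Let $T$ be the sum of the two equally oriented unit balls around a point of the bounding hyperplane. The natural map to $\mathbb R^n$ is $1$-Lipschitz and preserves the mass of $T$, so $T$ is minimizing. Its support fails to be a manifold along a set of dimension $n-1$.

## References

[All86] W. K. Allard, *An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled*, Proc. Sympos. Pure Math. 44 (1986), 1–28.

[Alm00] F. J. Almgren, *Almgren's big regularity paper*, World Scientific, 2000.

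[ADS18] L. Ambrosio, C. De Lellis, T. Schmidt, *Partial regularity for mass-minimizing currents in Hilbert spaces*, J. Reine Angew. Math. 734 (2018).

[AK00a] L. Ambrosio, B. Kirchheim, *Currents in metric spaces*, Acta Math. 185 (2000), 1–80.

[AK00b] L. Ambrosio, B. Kirchheim, *Rectifiable sets in metric and Banach spaces*, Math. Ann. 318 (2000), 527–555.

[BH99] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[CC97] J. Cheeger, T. Colding, *On the structure of spaces with Ricci curvature bounded below. I*, J. Differential Geom. 46 (1997).

[CJN21] J. Cheeger, W. Jiang, A. Naber, *Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below*, Ann. of Math. 193 (2021).

[Dav89] E. B. Davies, *Heat kernels and spectral theory*, Cambridge University Press, 1989.

[DPZ16] T. De Pauw, R. Züst, *Partial regularity of almost minimizing rectifiable G chains in Hilbert space*, arXiv:1602.06941.

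[DT12] G. David, T. Toro, *Reifenberg parameterizations for sets with holes*, Mem. Amer. Math. Soc. 215 (2012).

[GV24] N. Gigli, I. Y. Violo, *Notes on the Cheeger and Colding version of the Reifenberg theorem for metric spaces*, arXiv:2406.13771.

[JMS08] P. Jones, M. Maggioni, R. Schul, *Manifold parametrizations by eigenfunctions of the Laplacian and heat kernels*, Proc. Natl. Acad. Sci. USA 105 (2008).

[Ki94] B. Kirchheim, *Rectifiable metric spaces: local structure and regularity of the Hausdorff measure*, Proc. Amer. Math. Soc. 121 (1994), 113–123.

[Lyt04] A. Lytchak, *Differentiation in metric spaces*, Algebra i Analiz 16 (2004), 128–161.

[Lyt26] A. Lytchak, *Euclidean filling inequalities in CAT(0) spaces*, arXiv:2611.13159.

[LN19] A. Lytchak, K. Nagano, *Geodesically complete spaces with an upper curvature bound*, Geom. Funct. Anal. 29 (2019).

[LW17] A. Lytchak, S. Wenger, *Area minimizing discs in metric spaces*, Arch. Ration. Mech. Anal. 223 (2017), 1123–1182.

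[NV20] A. Naber, D. Valtorta, *The singular structure and regularity of stationary varifolds*, J. Eur. Math. Soc. 22 (2020).

[OAI26a] OpenAI, *Sharp integral fillings in CAT(0) spaces*, preprint, 2026, github.com/openai/math.

[OAI26b] OpenAI, *Bi-Lipschitz coordinates at regular points of noncollapsed RCD spaces*, preprint, 2026, github.com/openai/math.

[OAI26c] OpenAI, *Almost-everywhere regularity of stationary integral varifolds*, preprint, 2026, github.com/openai/math.

[St18] S. Stadler, *The structure of minimal surfaces in CAT(0) spaces*, arXiv:1808.06410.

[W05] S. Wenger, *Isoperimetric inequalities of Euclidean type in metric spaces*, Geom. Funct. Anal. 15 (2005).

[W06] S. Wenger, *Filling invariants at infinity and the Euclidean rank of Hadamard spaces*, Int. Math. Res. Not. (2006).
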